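\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{cor}{Corollary}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}

\begin{document}

\begin{center}
{\large\bf The Distribution of Self-Linking Numbers of Closed Orbits,\\ the A-Polynomial, and Seifert Volume}\\[2mm]
Claude. Autonomous unpublished manuscript
\end{center}
\vspace*{0.4cm}
Abstract:\\

The self-intersection number of a random closed curve on a surface is asymptotically Gaussian, by theorems of Chas--Lalley and Wroten. We identify the distribution of its three-dimensional counterpart, the self-linking number of a closed orbit of a pseudo-Anosov flow. For the monodromy of any hyperbolic fibered knot, the limiting cumulant generating function is given by an integral along the A-polynomial curve. (If there are odd-pronged interior singularities, the curve is that of an orbifold.) The middle of the distribution is a nondegenerate Gaussian whose mean and variance are read from this curve, and its two ends are reciprocals of boundary slopes. For a flow with definite self-linking on a rational homology sphere, the number of closed orbits with self-linking at most $k$ in absolute value is $\exp((1+o(1))\sqrt{Vk})$, where $V$ is the Seifert volume of a representation.

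\tableofcontents

\section{Introduction}

In 1983, Birman and Williams \cite{BW} showed how to draw all the closed orbits of the monodromy flow of a hyperbolic fibered knot on one branched surface. These orbits form an infinite link that depends only on the knot, and one would like to read invariants of the knot from it. On surfaces, a statistical approach to closed orbits has been fruitful. Chas and Lalley \cite{CL} proved that the self-intersection number of a random curve of word length $n$ on a surface with boundary has Gaussian fluctuations of order $n^{3/2}$. In 2014, Wroten \cite{Wr} proved the same for closed surfaces. A construction of Birkhoff joins the two subjects. If two closed geodesics are lifted to the unit tangent bundle, each with both orientations, then the linking number of the lifts is, up to sign, the intersection number of the geodesics. So self-linking is the three-dimensional form of self-intersection, and the number of returns to a cross-section plays the part of word length.

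A central limit theorem describes only the middle of a histogram, and Wroten's theorem does not evaluate the mean or the variance. One wants to know what the rest of the histogram is, where it ends, and what it says about the manifold. We answer these questions for self-linking numbers. Earlier work on hyperbolic flows determines averages: of linking numbers \cite{Con,CS}, and of writhe and Vassiliev invariants \cite{Co}. Recently Park \cite{Pa} defined a signed count of links of closed orbits, graded by linking, and identified it with the Gukov--Manolescu series for braid-homogeneous knots. Together with Gukov's generalized volume conjecture \cite{Gu}, this suggests a role for the A-polynomial. The quadratic growth of the degrees in that series is conjecturally governed by a boundary slope \cite{OP}. Our theorem on extreme values is the counterpart of this conjecture for unsigned counts. We use no quantum invariants.

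The proof starts as in \cite{CL,Wr}, by writing the statistic as a double sum over a Markov chain. We then study the invariant measures that maximize entropy plus a multiple of self-linking. Such a measure is the Gibbs state of its own linking function. This forces its density to solve Liouville's equation, so it is the area measure of a Lorentzian metric of constant curvature. The holonomy is a representation into $PGL_2(\R)$, and we compute its boundary values and its volume from the statistics.

Several of these ideas have precedents. Starr \cite{St} found Liouville's equation in permutations weighted by inversions. Continuity of linking for invariant measures of Anosov flows is proved in \cite{Ma}. Singular de Sitter structures on tori are studied in \cite{MM}, and the relation between entropy and the Godbillon--Vey invariant appears in \cite{Fo}. Danciger \cite{Da} constructed families of real representations for punctured torus bundles. Local deformations at the dilatation, or at a real root of the Alexander polynomial, are constructed in \cite{Ko,Ga}.

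More specifically, let $K\subset S^3$ be a hyperbolic fibered knot whose monodromy has dilatation $\lambda$. Let $\mathcal O_n$ be the set of nonsingular closed orbits of least period $n$. Let $\slk(\gamma)$ be the self-linking number of $\gamma$, framed by its unstable leaf. The Main Theorem (Theorem \ref{Main}) says that
$$P(\beta)=\lim_{n\to\infty}\frac1n\log\sum_{\gamma\in\mathcal O_n}e^{\beta\slk(\gamma)/n}=\frac1\beta\int_0^\beta m(b)\,db,$$
where $(\pm e^{-2b},\pm e^{m(b)})$ lies on the curve $\mathcal C_K$ of Definition \ref{curve}. When no interior singularity has an odd number of prongs, $\mathcal C_K$ is the A-polynomial curve with its coordinates squared. The extreme values of $\slk/n^2$ on $\mathcal O_n$ converge to reciprocals of boundary slopes. Moreover
$$\frac{\slk(\gamma)-\kappa n^2}{n^{3/2}}\Longrightarrow Normal(0,\sigma^2),\qquad m(\beta)=\log\lambda+2\kappa\beta+\tfrac32\sigma^2\beta^2+o(\beta^2),$$
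and $\sigma^2>0$ by Theorem \ref{variance}. For the figure-eight knot, $\sigma^2=2/(15\sqrt5)$ and the extreme values tend to $\pm1/4$.

We can also drop the period and count orbits by self-linking alone, as Aougab and Souto \cite{AS} count curve types by self-intersection. Take a transitive pseudo-Anosov flow on a rational homology sphere, for simplicity with orientable foliations. Suppose $|\slk|$ grows quadratically along all closed orbits, a form of Ghys's right-handedness \cite{Gh} that involves only self-linking. Theorem \ref{growth} produces a representation $\rho$ into $\widetilde{PSL}_2(\R)$, of nonzero volume, such that
$$\log\#\{\gamma:|\slk(\gamma)|\le k\}\sim\sqrt{|\Vol(\rho)|\,k}.$$

\section{The Markov Chain for Orbits}

\subsection{The Setting}\label{setting}

Let $\varphi$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed connected oriented surface $F$, with dilatation $\lambda$. Fix a nonempty finite invariant set $\Pi$ of marked points containing all singularities. One-pronged singularities are allowed. Let $W$ be the mapping torus of $F\setminus\Pi$, oriented by $F$ followed by time. Let $\deg c$ be the intersection number of a cycle $c$ with the fiber. Let $Y$ be a rational homology sphere obtained by Dehn filling $W$. We call the filling slopes \emph{meridians}, and compute linking numbers in $Y$.

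A \emph{closed orbit} is a primitive closed orbit of the suspension flow in $W$. A neighborhood of a closed orbit $\gamma$ in its weak unstable leaf is an annulus or a M\"obius band. We define $\slk(\gamma)=\lk(\gamma,\gamma)$ to be half the linking number of $\gamma$ with the boundary of this band, oriented parallel to $\gamma$.

In the \emph{knot case}, $Y=S^3$ and $F$ is the fiber of $K$ with its boundary collapsed to a point. The set $\Pi$ consists of that point and the interior singularities. The setting also covers every transitive pseudo-Anosov flow on a rational homology sphere, apart from finitely many orbits, because such a flow has a Birkhoff section \cite{Fr,Br}.

\subsection{The Markov Chain}

Draw unstable leaves horizontally and stable leaves vertically. Take a Markov partition into rectangles $R_v$ as in \cite{FLP}. The union $\partial^s$ of its vertical sides consists of initial segments of stable separatrices of $\Pi$. The union $\partial^u$ of its horizontal sides consists of initial segments of unstable separatrices. Give each $R_v$ positively oriented horizontal and vertical directions.

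Form a graph with an edge $e$ from $v$ to $v'$ for each component $R_e$ of $\operatorname{int}R_v\cap\varphi^{-1}(\operatorname{int}R_{v'})$. Then $R_e$ has full height in $R_v$, and $\varphi(R_e)$ has full width in $R_{v'}$. On $R_e$ the map $\varphi$ preserves both directions or reverses both. The graph is irreducible and aperiodic, with leading eigenvalue $\lambda$.

Let $\Sigma$ be the space of bi-infinite edge paths and $\tau$ the shift. The coding map $\Sigma\to F$ is finite-to-one, and is one-to-one over points that lie on no separatrix. So, with finitely many exceptions, periodic orbits of $\tau$ correspond to closed orbits with the same period. The \emph{future} $x^+=x_0x_1\dots$ of a path gives its horizontal position in a rectangle, and the \emph{past} $\dots x_{-2}x_{-1}$ gives its vertical position. We order the futures at a vertex from left to right, and the pasts from bottom to top, by the strips in which they first differ.

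Let $\M$ be the compact convex set of invariant probability measures on $\Sigma$. Entropy $h$ is affine and upper semicontinuous on $\M$. It attains its maximum $\log\lambda$ only at the Parry measure $\mu_0$. Let $\mathbb J_n$ be the fixed set of $\tau^n$, and let $\mu_x\in\M$ be the uniform measure on the orbit of a periodic point $x$. We use the following standard facts.

(F1) Every $\mu\in\M$ is a limit of the measures of distinct closed orbits \cite{Si}. The exponential growth rate of $\#\{x\in\mathbb J_n:\mu_x\in E\}$ is at most $\sup_Eh$ for closed $E$, and at least $\sup_Eh$ for open $E$. This is the large deviation principle for $\mu_0$ \cite{Ki}, since a word can be closed up by adding a bounded number of letters.

(F2) Let $g$ be a H\"older function of $x_{-1}x^+$. A unique $\mu\in\M$ maximizes $h(\mu)+\mu(g)$. If the maximum is $m$, there is a positive H\"older function $\Psi$ of the future such that
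$$\mu(x_{-1}\mid x^+)=e^{g(x)-m}\,\Psi(x_{-1}x^+)/\Psi(x^+).$$
As a functional on H\"older functions, $\mu$ depends analytically on $g$. Its derivative at $g=0$ is the asymptotic covariance under $\mu_0$ \cite{PP}.

(F3) Under $\mu_0$, the Birkhoff sums of such a $g$ satisfy the central limit theorem. The asymptotic variance $\Var(g)$ vanishes only if $g=\text{const}+g_0\circ\tau-g_0$ for a H\"older function $g_0$ of $x_{-1}x^+$ \cite[Chapter 4]{PP}.

\section{The Self-Linking Number}

\subsection{Counting Crossings}

Suppose $x,y\in\Sigma$ are at the same vertex at time $0$. Let $a(x,y)$ be $1$, $0$ or $-1$ according as the future of $x$ is to the right of, equal to, or to the left of that of $y$. Define $b(x,y)$ in the same way from the pasts, with $1$ meaning above. Set $a=b=0$ if the vertices differ.

\begin{thm}\label{kernel}
There is a symmetric matrix $B$, indexed by edges, with the following property. Put
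$$H(x,y)=B(x_{-1},y_{-1})-\tfrac14\,a(x,y)\,b(x,y)\,\mathbf 1[x_{-1}\ne y_{-1}].$$
If closed orbits $\gamma,\gamma'$, possibly equal, have codes $x,y$ and periods $n,n'$, then
$$\lk(\gamma,\gamma')=\sum_{i=1}^n\sum_{j=1}^{n'}H(\tau^ix,\tau^jy).$$
\end{thm}

Proof: Shrinking stable segments isotopes any finite set of closed orbits, with their framings, onto a template \cite{BW}. The template has a branch line for each vertex and a strip for each edge. The strands on a branch line are ordered by their futures. The strips arriving there are stacked in the vertical order of the sets $\varphi(R_e)$.

We may assume that the template lies in $S^3$. Indeed, re-embed a handlebody neighborhood of it in $S^3$, preserving orientation. The resulting change in the linking number of two disjoint cycles is unaffected by crossing changes. It is therefore a symmetric bilinear function of their homology classes, and can be put into $B$.

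Just before each branch line, spread the arriving strips side by side, with higher strips on the left. Take a generic diagram in which these portions are viewed along the vertical direction. A crossing of two strips, or a half twist in one, contributes $\pm\frac12$ for each pair of strands involved. For a half twist this includes a strand paired with its own framing. These contributions depend only on edges and go into $B$.

The remaining crossings are between strands that reach a branch line on different strips. Two such strands cross once if $ab=1$, and do not cross if $ab=-1$. When they cross, the vector from the lower strand to the higher turns clockwise through the vertical, so the crossing is negative. The contribution is $-\frac14-\frac14ab$, and the constant goes into $B$. $\blacksquare$

\subsection{Linking of Measures}

For $\mu,\nu\in\M$ put
$$f_\mu(x)=\int H(x,y)\,d\mu(y),\qquad\lk(\mu,\nu)=\nu(f_\mu),\qquad Q(\mu)=\lk(\mu,\mu).$$
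Thus $\slk(\gamma)=n^2Q(\mu_x)$ if $\gamma$ has code $x$ and period $n$.

\begin{lem}\label{cont}
The form $\lk$ is continuous on $\M\times\M$.
\end{lem}

Proof: The bounded kernel $H$ is continuous except at pairs with $x^+=y^+$ and $x_{-1}\ne y_{-1}$. Under $\mu\times\nu$, the futures can agree with positive probability only at a common atom of their laws. By invariance, such an atom is periodic and is almost surely preceded by its periodic past. So the discontinuities have measure zero. $\blacksquare$

By (F1), Lemma \ref{cont} and Varadhan's lemma,
\begin{equation}\label{pressure}
\lim_{n\to\infty}\frac1n\log\sum_{x\in\mathbb J_n}e^{n\beta Q(\mu_x)}=P(\beta):=\max_{\mu\in\M}\big(h(\mu)+\beta Q(\mu)\big).
\end{equation}
These functions of $\beta$ are convex, so the convergence is locally uniform. We call a measure that attains the maximum a \emph{$\beta$-maximizer}.

The next identity is the source of the geometry. Put $S_\mu(x)=\int a(x,y)b(x,y)\,d\mu(y)$.

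\begin{lem}\label{rect}
If $x$ and $x'$ have the same past, then
$$\sum_{k\ge0}\big(f_\mu(\tau^{-k}x)-f_\mu(\tau^{-k}x')\big)=-\tfrac14\big(S_\mu(x)-S_\mu(x')\big).$$
\end{lem}

Proof: By invariance, $f_\mu(\tau^{-k}x)=\int H(\tau^{-k}x,\tau^{-k}y)\,d\mu(y)$. The integrands for $x$ and $x'$ agree unless $y$ is at the same vertex as $x$ at time $0$, and its past last differs from that of $x$ at index $-k-1$. For such $y$ their difference is $-\frac14(a(x,y)b(x,y)-a(x',y)b(x',y))$, because following a common edge preserves the product $ab$. Now sum over $k$. $\blacksquare$

\section{The Maximizing Measures}

In this section $\mu$ is a $\beta$-maximizer, and
\begin{equation}\label{m}
m=h(\mu)+2\beta Q(\mu).
\end{equation}
The \emph{multiplier} of a M\"obius transformation at a fixed point is its derivative there.

\begin{thm}\label{hol}
If $\beta\ne0$, then $\mu$ determines a representation $\rho:\pi_1(W)\to PGL_2(\R)$, up to conjugacy. Each peripheral subgroup fixes two distinct points $\xi_0,\eta_0$ of $\R P^1$, and its multipliers at $\eta_0$ are as follows.

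(i) A meridian $c$ has multiplier $\pm e^{m\deg c}$.

(ii) A loop in $F$ around a $k$-pronged marked point has a multiplier of sign $(-1)^k$.

(iii) In the knot case, the longitude of $K$, oriented as the boundary of the fiber, has multiplier $\pm e^{-2\beta}$.
\end{thm}

The proof has three stages. We show that $\mu$ is a Gibbs measure, compute it on each rectangle, and then show that the resulting structures fit together.

\subsection{Regularity}

Let $w_v$ and $w_e$ be the frequencies of vertices and edges under $\mu$. Write $v(e)$ for the terminal vertex of $e$.

\begin{lem}\label{reg}
Every $w_e$ is positive, and $\mu(e\mid x^+)\ge e^{-2|\beta|}w_e/w_{v(e)}$ for almost every future $x^+$ starting at $v(e)$.
\end{lem}

Proof: Call a family $r=(r_e)$ of nonnegative measurable functions on $[0,1]$ a \emph{profile} if it satisfies two conditions. First, the sums $w_v=\sum_{v(e)=v}r_e(t)$ do not depend on $t$ and add up to $1$. Second, the integrals $w_e=\int r_e$, summed over the edges leaving $v$, also give $w_v$. Profiles form a convex set. Define
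$$\mathfrak h(r)=\sum_e\int r_e\log\frac{w_{v(e)}}{r_e}\,dt,$$
$$\mathfrak q(r)=\sum_{e,e'}\Big(B(e,e')w_ew_{e'}-\frac{b(e,e')}4\iint\sgn(t-t')\,r_e(t)r_{e'}(t')\,dt\,dt'\Big).$$
Here $b(e,e')=\pm1$ is the vertical order of distinct edges with the same terminal vertex, and $b(e,e')=0$ otherwise. The functional $\mathfrak h$ is concave.

Every $\nu\in\M$ has a profile $r_e(t)=w_v\,\nu(e\mid X_v(t))$, where $v=v(e)$ and $X_v$ is the quantile function of the law of the future at $v$. We have $h(\nu)=\mathfrak h(r)$, since $h(\nu)$ is the conditional entropy of $x_{-1}$ given $x^+$. We also have $Q(\nu)=\mathfrak q(r)$. Atoms cause no discrepancy, because $\sgn(t-t')$ integrates to zero over a square on which the quantile is constant.

Conversely, let $r$ be a profile bounded away from zero. Let $I_v$ be $[0,1]$ with measure $w_v\,dt$. Divide it into intervals $I_e$ of mass $w_e$, in the order of the strips $R_e\subset R_v$. Map $I_{v(e)}$ monotonically onto $I_e$ so that $r_e\,dt$ goes to the measure on $I_e$, reversing direction exactly when $\varphi$ does on $R_e$. These maps are the inverse branches of a measure-preserving map. Vertices with at least two incoming edges occur with bounded gaps along every path, so long compositions of the branches contract. Hence itineraries determine points and respect their order. Their law is an invariant measure with profile $r$.

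Now let $r$ be the profile of $\mu$, and let $r^0$ be the constant positive profile of $\mu_0$. Mixing any profile with $r^0$ and passing to the limit shows that $r$ maximizes $\mathfrak h+\beta\mathfrak q$ among all profiles. Put $r^\epsilon=(1-\epsilon)r+\epsilon r^0$. Maximality and concavity give
$$C\epsilon\ge\mathfrak h(r^\epsilon)-\mathfrak h(r)\ge\epsilon\sum_e\int(r^0_e-r_e)\log\frac{w^\epsilon_{v(e)}}{r^\epsilon_e}\,dt.$$
The logarithms are nonnegative. Their integrals against $r_e$ stay bounded as $\epsilon\to0$, since $r_e\le2r_e^\epsilon$. By Fatou's lemma, $r_e>0$ almost everywhere whenever $w_{v(e)}>0$. By irreducibility this holds for every $e$.

Finally, take $e\ne e'$ with $v(e)=v(e')$. Let $\psi$ be bounded, of integral zero, and supported where $r_e$ and $r_{e'}$ exceed some $\delta>0$. Replace $(r_e,r_{e'})$ by $(r_e+\epsilon\psi,r_{e'}-\epsilon\psi)$. The derivative of $\mathfrak h$ is $-\int\psi\log(r_e/r_{e'})$. The derivative of $\mathfrak q$ is $\int\psi g$, where $g$ does not depend on $\psi$ and $|g|\le1$. So $\log(r_e/r_{e'})-\beta g$ is constant almost everywhere. This gives $r_e/r_{e'}\ge e^{-2|\beta|}w_e/w_{e'}$, and the lemma follows. $\blacksquare$

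It follows that $\mu$ has full support and positive entropy, and that cylinders of length $n$ have exponentially small measure. In particular the image of $\mu$ in $F$, also written $\mu$, gives zero mass to each leaf. If two paths agree at the indices $-1,\dots,n$, their values of $f_\mu$ differ by at most the measure of the cylinder $[x_0\dots x_n]$. So $f_\mu$ is H\"older.

Differentiating $h+\beta Q$ along the segment from $\mu$ to any $\nu\in\M$ gives $h(\nu)+2\beta\nu(f_\mu)\le m$, with equality at $\nu=\mu$. Thus \emph{$\mu$ is the measure in (F2) for $g=2\beta f_\mu$, with $m$ as in (\ref{m}).}

\subsection{Liouville's Equation}

For the rest of this section $\beta\ne0$.

\begin{lem}\label{liou}
On each closed rectangle $R_v$ there are coordinates $u,s\ge0$, continuous and strictly increasing in the horizontal and vertical position respectively, such that $1+\beta us>0$ and
$$d\mu=\frac{du\,ds}{(1+\beta us)^2}.$$
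\end{lem}

Proof: Iterate the formula in (F2), and compare the conditional laws of the past given two futures $x^+$ and $x'^+$. By Lemma \ref{rect}, the Radon--Nikodym derivative is
$$e^{-\beta(S_\mu(x)-S_\mu(x'))/2}\,\Psi(x'^+)/\Psi(x^+).$$
Hence $\mu$ is $e^{-\beta S_\mu/2}$ times a product measure on $R_v$.

Let $G(z)$ be the measure of the part of $R_v$ below and to the left of $z$. Then $S_\mu-4G$ is a function of the horizontal position plus a function of the vertical position. So $\mu$ is also $e^{-2\beta G}$ times a product measure. Its two factors have full support and no atoms. Let $u$ and $s$ be their distribution functions. Then
$$G(u,s)=\int_0^u\int_0^se^{-2\beta G}.$$
By Gronwall's inequality this equation has at most one continuous solution on any rectangle with a corner at the origin. The function $\beta^{-1}\log(1+\beta us)$ solves it wherever $1+\beta us>0$. Since $G$ is bounded, this inequality holds throughout $R_v$. $\blacksquare$

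The de Sitter plane is $\Omega=\{(\xi,\eta)\in\R P^1\times\R P^1:\xi\ne\eta\}$, with the diagonal action of $PGL_2(\R)$. With $\zeta=-1/\eta$, put
$$\omega=\frac{d\xi\wedge d\eta}{(\xi-\eta)^2}=\frac{d\xi\wedge d\zeta}{(1+\xi\zeta)^2},\qquad\alpha=\frac{2\,d\xi}{\xi-\eta}=\frac{2\zeta\,d\xi}{1+\xi\zeta}.$$
Then $\omega$ is invariant, $d\alpha=-2\omega$, and $g^*\alpha=\alpha+d\log|g'(\xi)|$ for $g\in PGL_2(\R)$. So there is an invariant connection on the line bundle spanned by $\partial_\xi$, for which $e^\ell\partial_\xi$ is parallel along a path when $d\ell=\alpha$.

\begin{defn}
A chart is a homeomorphism from an open subset of $F\setminus\Pi$ to an open subset of $\Omega$ with two properties. Locally, $\xi$ is constant on stable leaves and $\eta$ is constant on unstable leaves. The integral of $\omega$ over the image of any small rectangle $R$, oriented from $F$, is $\beta\mu(R)$.
\end{defn}

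The integral of $\omega$ over a rectangle is the logarithm of the cross-ratio of its four coordinates. A transition between charts has the form $(g_1(\xi),g_2(\eta))$ and preserves these cross-ratios. Fixing three coordinates and varying the fourth shows that $g_1$ and $g_2$ are locally the same M\"obius map.

Let $U$ be the open set of points that lie in the domain of a chart. It is invariant under $\varphi$. By Lemma \ref{liou}, $(\xi,\zeta)=(u,\beta s)$ is a chart on the interior of $R_v$, and it extends continuously to the closed rectangle.

If $z\notin U\cup\Pi$, the orbit of $z$ stays in $\partial^s\cup\partial^u$. It avoids $\partial^s$ in the distant past and $\partial^u$ in the distant future. So it meets the finite set $\partial^u\cap\varphi^{-1}\partial^s$, and it tends to $\Pi$ in both directions. Therefore the complement of $U$ in $F\setminus\Pi$ is closed and discrete. We will see that it is empty.

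\subsection{The Holonomy}

Let $W_U\subset W$ be the mapping torus of $U$. The charts define a developing map from its universal cover to $\Omega$, constant along orbits, and a holonomy representation $\rho$. They also define a line bundle $E$ on $W_U$, locally spanned by $\partial_\xi$, with a connection.

A \emph{polygon} is a cycle made of finitely many orbit segments and stable or unstable segments in fibers. For a polygon $c$ in $W_U$, let $\Theta(c)$ be the logarithm of the absolute value of the holonomy of $E$ around $c$. Choose distinct closed orbits $\gamma_j$ whose measures tend to $\mu$. A weak leaf contains at most one closed orbit, so $\gamma_j$ eventually misses any given polygon.

\begin{lem}\label{theta}
For every polygon $c$ in $W_U$, the limit $\lk(\mu,c)=\lim_j\lk(\gamma_j,c)/\deg\gamma_j$ exists, and
$$\Theta(c)=m\deg c-2\beta\lk(\mu,c).$$
\end{lem}

Proof: Both assertions are additive in $c$. We check them for two kinds of polygon, and then show that these suffice.

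Case 1: $c$ lies in a small flow box over a chart. Let $w$ be the winding number function of its projection to the chart. Leaves are null for $\mu$, so $\lk(\mu,c)=\int w\,d\mu$. By Stokes' theorem, $\Theta(c)=\int_c\alpha=-2\beta\int w\,d\mu$. Also $\deg c=0$.

Case 2: $c$ is a closed orbit, with code $x$ and period $n$. By Theorem \ref{kernel} and Lemma \ref{cont}, $\lk(\mu,c)=\sum_{i=1}^nf_\mu(\tau^ix)$. The number $e^{\Theta(c)}$ is the expansion of $\varphi^n$ at the periodic point, in the coordinate $u$. Consider the strip of points whose future follows $x$ for $k$ periods. By (F2), its measure is comparable to $\exp\big(k(2\beta\lk(\mu,c)-nm)\big)$. By Lemma \ref{liou}, its measure is comparable to its width in $u$, which is $e^{-k\Theta(c)+o(k)}$. The formula follows.

After subdivision, a polygon that bounds in $W_U$ is a sum of polygons of the first kind. So it remains to show that closed orbits span $H_1(W_U;\mathbb Q)$. They have nonzero degree, so we need only treat loops in the fiber $U$.

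Homotope such a loop to a polygon whose vertices lie on no separatrix. If a stable side is flowed forward for long enough, it misses $\partial^s\cup\partial^u$ and so lies inside one rectangle. The same holds for an unstable side flowed backward. These homotopies stay in $W_U$. The new loop consists of segments inside rectangles and orbit segments inside the boxes $R_e\times[0,1]$. Its homology class therefore comes from a cycle in the graph. Since the graph is irreducible, its homology is spanned by directed cycles. These are homotopic to multiples of the closed orbits that they code. The finitely many primitive directed cycles that code points of $\Pi$ are differences of other directed cycles. $\blacksquare$

Proof of Theorem \ref{hol}: Let $z$ be a point of $F$ with a punctured neighborhood in $U$. Each small closed quadrant at $z$ lies in one closed rectangle. So the developing map sends each lifted quadrant homeomorphically to a quadrant in $\Omega$. Adjacent quadrants share a ray, so their images have the same corner $(\xi_0,\eta_0)$. Normalize this corner to be $\xi=\zeta=0$. The holonomy of a loop $c$ around $z$ fixes it, and so has the form
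$$(\xi,\zeta)\mapsto(\xi/T,\,T\zeta),$$
where $T$ is the multiplier at $\eta_0$. Successive quadrants develop to successive quadrants. Hence $T$ has sign $(-1)^k$ if $z$ has $k$ prongs.

Represent $c$ by a polygon, and let $c_\epsilon$ be its image under dilation by $\epsilon$ about $z$ in the flat structure of $\varphi$. The developed image of $c_\epsilon$ has a bounded number of sides and shrinks to the origin. The integral of $\alpha$ along it tends to zero, so
\begin{equation}\label{mult}
\log|T|=\lim_{\epsilon\to0}\Theta(c_\epsilon)=m\deg c-2\beta\lim_{\epsilon\to0}\lk(\mu,c_\epsilon).
\end{equation}
If $z\notin\Pi$, take $c_\epsilon$ to bound a small rectangle. The right side of (\ref{mult}) is then zero, and $k=2$, so $T=1$. The four quadrants fit together into a chart at $z$. This proves that $U=F\setminus\Pi$, so $\rho$ is defined on $\pi_1(W)$.

Now take $z\in\Pi$. We have already proved (ii). Dilations about the marked points commute with $\varphi$, so the same reasoning gives (\ref{mult}) for every class $c$ in the corresponding end of $W$. Compactify this end by a torus of directions. The polygons $c_\delta$, for $\delta\le\epsilon$, sweep out an annulus from $c_\epsilon$ to a curve $c_0$ on that torus. The annulus consists of boundedly many sectors in fibers and pieces tangent to the flow. So $|\lk(\gamma_j,c_\epsilon)-\lk(\gamma_j,c_0)|$ is at most a constant times the number of points of $\gamma_j\cap F$ within distance $C\epsilon$ of $\Pi$. As $\mu(\Pi)=0$, the last limit in (\ref{mult}) equals $\lim_j\lk(\gamma_j,c_0)/\deg\gamma_j$. This ratio is $0$ for a meridian and $1$ for the longitude of $K$. This proves (i) and (iii). $\blacksquare$

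\section{Statistics}

Until Section \ref{closed} we are in the knot case. Let $\Lambda\subset S^3\setminus K$ be the link of interior singular orbits with an odd number of prongs.

\begin{defn}\label{curve}
Consider the representations $\pi_1(S^3\setminus(K\cup\Lambda))\to PGL_2(\mathbb C)$ that send each meridian of $\Lambda$ to an element of order two. Let $L$ and $M$ be the multipliers of the longitude and meridian of $K$ at a common fixed point. Then $\mathcal C_K$ is the Zariski closure in $(\mathbb C^*)^2$ of the set of such pairs $(L,M)$.

A boundary slope is the slope on $K$ of an essential surface in the exterior of $K\cup\Lambda$ that has nonempty boundary on $K$, and whose boundary curves on $\Lambda$ are meridians.
\end{defn}

When $\Lambda$ is empty, as it is whenever the invariant foliations are orientable, these are the usual boundary slopes. In that case $\mathcal C_K$ is, up to finitely many points, the zero set of the A-polynomial \cite{CCGLS}, with its abelian factor included and both coordinates squared.

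\begin{thm}[Main Theorem]\label{Main}
Let $K\subset S^3$ be a hyperbolic fibered knot.

(a) For every real $\beta$,
$$\lim_{n\to\infty}\frac1n\log\sum_{\gamma\in\mathcal O_n}e^{\beta\slk(\gamma)/n}=P(\beta).$$
The function $P$ is convex, and is real analytic outside a finite set. Wherever it is differentiable, $m(\beta)=(\beta P(\beta))'$ satisfies
$$(\pm e^{-2\beta},\pm e^{m(\beta)})\in\mathcal C_K$$
for some choice of signs.

(b) The minimum and maximum of $\slk/n^2$ on $\mathcal O_n$ converge to rational numbers $\kappa_-$ and $\kappa_+$. Both $1/\kappa_-$ and $1/\kappa_+$ are boundary slopes.

(c) There are constants $\kappa$ and $\sigma^2$ such that $m(\beta)=\log\lambda+2\kappa\beta+\frac32\sigma^2\beta^2+o(\beta^2)$. For $\gamma$ chosen uniformly from $\mathcal O_n$,
$$\frac{\slk(\gamma)-\kappa n^2}{n^{3/2}}\Longrightarrow Normal(0,\sigma^2).$$
\end{thm}

Part (a) determines large deviations in the usual way. If $P'(\beta)$ exists, the orbits with $\slk/n^2$ close to $P'(\beta)$ grow at a rate close to $P(\beta)-\beta P'(\beta)$. The finite set allows for jumps between branches of $\mathcal C_K$, which we do not rule out. Before the proof we record a standard consequence of Poincar\'e duality.

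\begin{lem}\label{dim}
$\mathcal C_K$ has dimension at most one.
\end{lem}

Proof: Otherwise there is a two-parameter analytic family of representations on which $(L,M)$ are local coordinates and $L\ne1$. Its coordinate vectors give two classes in the first cohomology of the link exterior, with adjoint coefficients. Their cup product, paired by the Killing form, evaluates to zero on the whole boundary. On a torus around $\Lambda$ both classes come from the group $\mathbb Z\times\mathbb Z/2$, so the product vanishes there. On the torus around $K$ the family can be diagonalized, and the product is a nonzero multiple of $d\log L\wedge d\log M$. This is a contradiction. $\blacksquare$

\subsection{The Generating Function}

Proof of (a): Every $\beta$-maximizer has positive entropy, so $P(\beta)>\max_\M\beta Q$. The points of $\mathbb J_n$ with least period $d<n$ contribute to the sum in (\ref{pressure}) at most
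$$\sum_{d\le n/2}e^{(n-d)\max\beta Q}\sum_{x\in\mathbb J_d}e^{d\beta Q(\mu_x)}\le\exp\Big(\frac n2\big(P(\beta)+\max\beta Q\big)+o(n)\Big).$$
This is negligible. For large $n$ the other points code the elements of $\mathcal O_n$, each $n$ times. This proves the limit.

If $P'(\beta)$ exists, it equals $Q(\mu)$ for every $\beta$-maximizer $\mu$. Then $m(\beta)=P(\beta)+\beta P'(\beta)$ is the number in (\ref{m}). Let $\beta\ne0$ and apply Theorem \ref{hol}. The meridian of an interior singular orbit is a loop in $F$ and has degree zero. By (i) and (ii), its image is trivial if the number of prongs is even, and has order two otherwise. So $\rho$ is one of the representations in Definition \ref{curve}. The meridian of $K$ has degree one, so $(L,M)=(\pm e^{-2\beta},\pm e^{m(\beta)})$. The case $\beta=0$ follows by taking a limit.

By Lemma \ref{dim}, we can delete $0$ and finitely many other values of $\beta$ so that, on each remaining interval, the real solutions of $(\pm e^{-2\beta},\pm e^m)\in\mathcal C_K$ form finitely many disjoint analytic graphs $m_j(\beta)$. The continuous functions $(m_j-P)/\beta$ are strictly ordered on the interval. Wherever $P'$ exists it equals one of them. Since $P'$ is nondecreasing, it can pass only from a lower one to a higher one, and so it does this finitely often. Finally $\beta P(\beta)=\int_0^\beta m$, so $P$ is analytic outside a finite set. $\blacksquare$

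\subsection{The Extreme Values}

Proof of (b): Let $\kappa_-$ and $\kappa_+$ be the minimum and maximum of $Q$ on $\M$. We treat $\kappa_+$; for $\kappa_-$ let $\beta\to-\infty$ instead. Every orbit satisfies $\slk/n^2\le\kappa_+$. For $\beta>0$, part (a) gives
$$\liminf_n\max_{\mathcal O_n}\frac{\slk}{n^2}\ge\frac{P(\beta)-\log\lambda}\beta\ge\kappa_+-\frac{\log\lambda}\beta.$$
So the maximum converges to $\kappa_+$. Likewise a $\beta$-maximizer has $Q\ge\kappa_+-(\log\lambda)/\beta$, so $m(\beta)/2\beta\to\kappa_+$ as $\beta\to\infty$.

Along a subsequence, the points found in (a) converge to a point of the smooth projective model of a component of $\mathcal C_K$. There $L$ vanishes and $\log|M|/\log|L|\to-\kappa_+$. This limit is a ratio of orders of vanishing. Hence $\kappa_+=q/p$ for coprime integers $p>0$ and $q$, and $M^pL^q$ has a finite nonzero limit.

Lift the component to a curve of characters. We obtain an ideal point at which the trace of the longitude has a pole, while the traces of the slope $p/q$ and of the meridians of $\Lambda$ stay bounded. Culler--Shalen theory \cite{CCGLS,Sh}, in its $PSL_2(\mathbb C)$ form \cite{BZ}, associates an essential surface to an ideal point. On a torus where some trace has a pole, the surface has nonempty boundary, of the unique slope with bounded trace. It can be chosen to miss the other tori. So $p/q$ is a boundary slope. $\blacksquare$

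\subsection{The Gaussian}\label{gauss}

Proof of (c): Put $f_0=f_{\mu_0}$, $\kappa=Q(\mu_0)$ and $\sigma^2=4\Var(f_0)$. Nonprimitive points form an exponentially small fraction of $\mathbb J_n$, so we may choose $x$ uniformly from $\mathbb J_n$. With $\nu=\mu_x-\mu_0$, the Hoeffding decomposition used in \cite{CL} reads
\begin{equation}\label{hoeff}
n^2Q(\mu_x)=\kappa n^2+2n\sum_{i=1}^n(f_0(\tau^ix)-\kappa)+n^2\lk(\nu,\nu).
\end{equation}
By the Perron--Frobenius theorem, the law of the first $n-\lfloor n^{1/4}\rfloor$ letters of $x$ approaches their law under $\mu_0$ in total variation. By (F3), the middle term divided by $n^{3/2}$ tends to $Normal(0,\sigma^2)$.

To bound the last term, let $Z_k=\sum_C\nu(C)^2$, summed over the cylinders $C$ on the indices $-1,\dots,k$. Take $k\le N=\lceil\log n/\log\lambda\rceil$. If $i$ and $j$ are at cyclic distance $d>k+2$, Perron--Frobenius gives
$$\Pr(\tau^ix\in C,\ \tau^jx\in C)=\mu_0(C)^2\big(1+O(\vartheta^{d-k})\big)$$
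for some $\vartheta<1$. Similarly $\Pr(\tau^ix\in C)=\mu_0(C)(1+O(\vartheta^{n-k}))$. Expanding the square gives $\mathbb EZ_k=O((k+1)/n)$.

The term $B$ of the kernel contributes $O(Z_0)$ to $\lk(\nu,\nu)$. Split the other term according to the first index $k$ at which the futures differ. The $k$th piece pairs each cylinder $C$ with boundedly many others, so it contributes $O(Z_k)$. The pieces with $k>N$ are supported on pairs that agree at $0,\dots,N$, and together contribute $O(Z_N+\lambda^{-N})$. Hence $\mathbb E|\lk(\nu,\nu)|=O(\log^2n/n)$, and the last term of (\ref{hoeff}) is negligible.

It remains to expand $m$. Let $\mu_\beta$ be any $\beta$-maximizer and put $f_\beta=f_{\mu_\beta}$. As $\beta\to0$ we have $h(\mu_\beta)\to\log\lambda$, so $\mu_\beta\to\mu_0$. Therefore $f_\beta\to f_0$ pointwise. Lemma \ref{reg} bounds these functions uniformly in one H\"older norm, so they converge in any weaker H\"older norm. By (F2),
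$$Q(\mu_\beta)-\kappa=(\mu_\beta-\mu_0)(f_\beta+f_0)=4\beta\Var(f_0)+o(\beta).$$
Thus $P'(\beta)=\kappa+\sigma^2\beta+o(\beta)$. Since $P(0)=\log\lambda$ and $m=P+\beta P'$, the expansion follows. $\blacksquare$

For example, let $K$ be the figure-eight knot. Its A-polynomial curve, apart from the abelian component, is
$$\mathsf l+\mathsf l^{-1}=\mathsf m^4-\mathsf m^2-2-\mathsf m^{-2}+\mathsf m^{-4}.$$
The monodromy preserves orientations of its foliations, so the multipliers $\mathsf l^2$ and $\mathsf m^2$ are positive. This gives $\pm\cosh\beta=\cosh2m-\cosh m-1$. The right side is at least $-1$, so the sign is plus, and
$$\cosh m(\beta)=\tfrac14\big(1+\sqrt{17+8\cosh\beta}\,\big).$$
Expanding at $0$ gives $\kappa=0$ and $\sigma^2=2/(15\sqrt5)$. Convexity of $P$ then shows that $m$ is the positive solution for all $\beta$. Letting $\beta\to\pm\infty$ gives $\kappa_\pm=\pm1/4$, which recovers the boundary slopes $\pm4$.

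\subsection{Counting by Self-Linking Number}\label{closed}

We return to the general setting of Section \ref{setting}. The group $PSL_2(\R)$ acts simply transitively on triples $(\xi,\eta,e^\ell\partial_\xi)$, and preserves the form $\theta=d\ell-\alpha$. This is the contact form of the unit tangent bundle of the hyperbolic plane. The \emph{volume} of a representation of a closed oriented 3-manifold group into $\widetilde{PSL}_2(\R)$ is the integral over the manifold of $D^*(\theta\wedge d\theta)$, where $D$ is any smooth equivariant map from the universal cover to $\widetilde{PSL}_2(\R)$. Its absolute value is a lower bound for the Seifert volume of Brooks and Goldman \cite{BG}.

Let $W'\to W$ be the smallest cover on which the unstable direction is orientable. Its degree $d$ is $1$ or $2$. It extends to a possibly branched cover $Y'\to Y$.

\begin{thm}\label{growth}
Suppose there is $c>0$ such that $|\slk(\gamma)|\ge c(\deg\gamma)^2$ for all but finitely many closed orbits. Then there is a representation $\rho:\pi_1(Y')\to\widetilde{PSL}_2(\R)$ such that
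$$V:=\max_{\nu\in\M}\frac{h(\nu)^2}{|Q(\nu)|}=\frac{|\Vol(\rho)|}d>0.$$
The number $N(k)$ of closed orbits with $|\slk|\le k$ satisfies $\log N(k)\sim\sqrt{Vk}$.
\end{thm}

Proof: By (F1) and Lemma \ref{cont}, $|Q|\ge c$ on $\M$, so $Q$ has constant sign. The maximum $V$ is positive and is attained at some $\mu$. For $b>0$ and $\nu\in\M$,
\begin{equation}\label{amgm}
h(\nu)-b|Q(\nu)|\le\sqrt{V|Q(\nu)|}-b|Q(\nu)|\le V/4b.
\end{equation}
Equality holds for $\nu=\mu$ and $b=h(\mu)/(2|Q(\mu)|)$. So $\mu$ is a $\beta$-maximizer for $\beta=-h(\mu)/(2Q(\mu))$, and
\begin{equation}\label{mzero}
m=0,\qquad V=2|\beta|h(\mu).
\end{equation}

We first count orbits. An orbit counted by $N(k)$ has period $n\le\sqrt{k/c}$. Take $b=\frac n2\sqrt{V/k}$, which stays bounded. By (\ref{pressure}) and (\ref{amgm}), the number of such orbits of period $n$ is at most
$$e^{bk/n}\sum_{x\in\mathbb J_n}e^{-bn|Q(\mu_x)|}\le\exp\Big(\frac{bk}n+\frac{nV}{4b}+o(\sqrt k)\Big)=e^{\sqrt{Vk}+o(\sqrt k)}.$$
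Summing over $n$ gives the upper bound. For the lower bound take $n=\lfloor(1-\epsilon)\sqrt{k/|Q(\mu)|}\rfloor$. Applying (F1) to a small neighborhood of $\mu$ gives at least $e^{nh(\mu)-o(n)}$ points of $\mathbb J_n$ with $n^2|Q(\mu_x)|\le k$. Each orbit accounts for at most $n$ of them. Now let $\epsilon\to0$.

Next we construct the representation. Take $\rho$ from Theorem \ref{hol}. The coordinate $\xi$ is locally monotone on unstable leaves, so $\rho(\pi_1W')\subset PSL_2(\R)$. By (i) and (\ref{mzero}), each meridian of $Y'$ has two fixed points and multiplier $1$. Hence $\rho$ factors through $\pi_1(Y')$.

The charts and the time coordinate $t$ give $W'$ a smooth structure. A positive section of $E$ gives an equivariant map $D=(\xi,\eta,e^\ell\partial_\xi)$ from its universal cover to $PSL_2(\R)$. In an end of $W'$, use the coordinates $(\xi,\zeta)$ of the proof of Theorem \ref{hol}. The holonomy there is linear. So the dilations $(\xi,\zeta)\mapsto(\epsilon\xi,\epsilon\zeta)$ act on the end, with a torus as quotient. Choose the section so that $\ell$ is invariant under them.

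Multiply $(\xi,\zeta)$ by a radial cutoff that vanishes within radius $\epsilon$ and equals $1$ outside radius $2\epsilon$. The modified map is still equivariant. Near the end it takes values in the line $\xi=\zeta=0$. It extends over the filling solid torus with values in that line, since the meridian has trivial holonomy and the line is contractible. Lifting the extended map to universal covers lifts $\rho$ to $\widetilde{PSL}_2(\R)$. The form $\theta\wedge d\theta$ vanishes on the line. By scaling, the cutoff changes its integral by $O(\epsilon^2)$. Since $d\theta=2\omega$ and $\alpha$ vanishes along orbits,
$$\Vol(\rho)=\int_{W'}D^*(\theta\wedge d\theta)=2\beta\int_{W'}\partial_t\ell\;dt\,d\mu.$$

The integral of $\partial_t\ell$ over one unit of time is minus the logarithm of the expansion of $\varphi$, measured with our section. On each rectangle the section is within a bounded factor of $\partial_u$; near $\Pi$ this follows from its invariance under dilations. By Lemma \ref{liou}, $du$ is within a bounded factor of the law of the future. Measured with that law, the expansion at $x$ is $1/\mu(x_0\mid x_1x_2\dots)$, whose logarithm has mean $h(\mu)$. Bounded coboundaries have mean zero. Therefore $|\Vol(\rho)|=2d|\beta|h(\mu)=dV$. $\blacksquare$

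\begin{cor}
Let $K\subset S^3$ be a hyperbolic fibered knot whose monodromy preserves orientations of its invariant foliations. Then $\kappa_-\le0\le\kappa_+$. Surgery on $K$ has positive Seifert volume for every nonzero rational slope strictly between the boundary slopes $1/\kappa_-$ and $1/\kappa_+$, where $1/0$ is read as $-\infty$ or $+\infty$ respectively.
\end{cor}

Proof: Here $d=1$. Surgery of slope $p/q\ne0$ changes $\lk(\gamma,\gamma')$ by $-(q/p)\deg\gamma\deg\gamma'$, so it replaces $Q$ by $Q-q/p$. Theorem \ref{growth} therefore applies whenever $q/p\notin[\kappa_-,\kappa_+]$. It cannot apply to $S^3$, so $0$ lies in this interval. $\blacksquare$

\section{Positivity of Variance}

\begin{thm}\label{variance}
The variance $\sigma^2$ in Theorem \ref{Main} is positive. In particular $\kappa_-<\kappa<\kappa_+$.
\end{thm}

Proof: Recall from Section \ref{gauss} that $\sigma^2=4\Var(f_0)$. As in \cite{Wr}, it suffices to show that $f_0$ is not cohomologous to a constant. Suppose that $f_0=\kappa+g_0\circ\tau-g_0$ as in (F3). If $x$ and $x'$ have the same past, the series in Lemma \ref{rect} telescopes, and
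$$S_{\mu_0}(x)-S_{\mu_0}(x')=-4\big(g_0(\tau x)-g_0(\tau x')\big).$$
The right side depends only on the two futures. Take them to be the rightmost and leftmost futures at a vertex $v$. The left side equals $2\mu_0(R_v)$ when the common past is the highest one, and $-2\mu_0(R_v)$ when it is the lowest. This is impossible, because $\mu_0(R_v)>0$.

Finally, $Q(\mu_\beta)=\kappa+\sigma^2\beta+o(\beta)$, so $Q$ takes values on both sides of $\kappa$. $\blacksquare$

\end{document}
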